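\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\def\O{\mathcal{O}}
\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\meas}{meas}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Diagonal cubic forms in characteristic $2$]{The sharp bound for diagonal cubic forms in six variables over $\F_q(t)$ in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $q$ be any power of $2$. We show that a non-singular diagonal cubic form in six variables over $\F_q[t]$ has $O(|P|^3)$ zeros of height less than $|P|$, uniformly in its coefficients. This bound is unconditional and best possible, and it removes the factor $|P|^\varepsilon$ from a theorem of Glas and Hochfilzer in characteristic $2$. We deduce that a positive proportion of $\F_q[t]$ consists of sums of three cubes of minimal degree. We also prove the Hardy--Littlewood formula for the number of representations of $m$ by such a form, apart from a bounded number of exceptional $m$ at each height.
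\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $K=\F_q(t)$ and $\O=\F_q[t]$. We write $|P|=q^{\deg P}$ for $P\in\O$ and $|\bm{x}|=\max_i|x_i|$ for $\bm{x}\in\O^n$. Given a diagonal cubic form
\begin{equation}\label{Eq:F}
F(\bm{x})=\sum_{i=1}^nF_ix_i^3,\qquad F_i\in\O\setminus\{0\},
\end{equation}
we are interested in the growth of
\[
N(P)=\#\{\bm{x}\in\O^n\colon |\bm{x}|<|P|,\ F(\bm{x})=0\}.
\]
The case $n=6$ is critical for the circle method, since the expected main term $|P|^{n-3}$ then has the same order as the square-root barrier $|P|^{n/2}$. Glas--Hochfilzer~\cite[Theorem 1.1]{GH} proved that
\begin{equation}\label{Eq:GH}
N(P)\ll|P|^{3+\varepsilon}
\end{equation}
for $n=6$ and $\cha(K)\neq3$. This settled a question of Davenport about
\[
M(P)=\#\{\bm{x}\in\O^6\colon|\bm{x}|<|P|,\ x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3\}.
\]
Their proof follows the conditional work of Hooley~\cite{Hooley97} and Heath-Brown~\cite{HB98} over $\mathbb{Q}$ and rests on Deligne's Riemann hypothesis.

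For applications to sums of three cubes it is essential to remove the $\varepsilon$. Building on work of Wang~\cite{Wang}, Browning--Glas--Wang~\cite{BGW1} did so for the Fermat cubic in a suitable region, and in~\cite{BGW2} they obtained an asymptotic formula. Both papers assume $\cha(K)>3$ and instances of the Ratios Conjecture. The geometric methods of Sawin~\cite{Sawin} and Hase-Liu~\cite{HL} give unconditional asymptotic formulae in Waring's problem under restrictions on $\F_q$, but they concern more than twice as many variables as the degree.

Our main result is the optimal form of~\eqref{Eq:GH} in characteristic $2$. It requires no hypothesis and no lower bound on $q$.

\begin{theorem}\label{Th:Main}
Let $\cha(K)=2$ and let $F$ be given by~\eqref{Eq:F} with $n=6$. Then
\[
N(P)\ll|P|^3,
\]
where the implied constant depends only on $q$. In particular, $M(P)\asymp|P|^3$.
\end{theorem}

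The proof also gives $N(P)\ll|P|^2$ for $n=4$, in place of the bound $|P|^{2+\varepsilon}$ in~\cite[Theorem 1.2]{GH}. Our first application is the counterpart in characteristic $2$ of the conditional main theorem of~\cite{BGW1}.

\begin{theorem}\label{Th:ThreeCubes}
Let $\cha(K)=2$. The polynomials $m\in\O$ that can be written as $m=x^3+y^3+z^3$, with $x,y,z\in\O$ monic of degree $\frac13\deg m$, have positive lower density in $\O$.
\end{theorem}

We can go beyond an upper bound if we allow the right hand side of the equation to vary. For $n=6$ and $m\in\O$, put
\[
N(P;m)=\#\{\bm{x}\in\O^6\colon|\bm{x}|<|P|,\ F(\bm{x})=m\}.
\]
Let $\mathfrak{S}$ and $\mathfrak{I}$ be the usual singular series and singular integral, which are defined in~\eqref{Eq:Sing}.

\begin{theorem}\label{Th:Asymp}
Let $\cha(K)=2$, let $F$ be given by~\eqref{Eq:F} with $n=6$ and let $\eta>0$. There is a constant $C=C(q,F,\eta)$ such that, for every non-zero $P\in\O$, the inequality
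\[
\left|N(P;m)-\mathfrak{S}(m)\,\mathfrak{I}(m/P^3)\,|P|^3\right|\leq\eta|P|^3
\]
fails for at most $C$ polynomials $m\in\O$.
\end{theorem}

Here $m$ has $\asymp|P|^3$ relevant values, while $C$ is independent of $P$. One expects $m=0$ to be exceptional when the hypersurface $F=0$ contains a rational plane, since such planes should contribute a second main term. We do not obtain an asymptotic formula for $N(P)$ itself, and our method does not apply in odd characteristic.

All of these results follow from a large values estimate. In characteristic $2$ the map $x\mapsto x^3$ is quadratic over $\F_2$, so that a cubic Weyl sum is a quadratic Gauss sum. This observation is classical; see Carlitz~\cite{Carlitz} for finite fields, and Cherly~\cite{Cherly} and Car~\cite{Car} for earlier work on cubic Weyl sums in characteristic $2$. The size of the sum is controlled by the \emph{radical}
\[
R_B(\alpha)=\{h\in\O\colon|h|<q^B,\ \psi(\alpha hx(h+x))=1\text{ for all }x\in\O\text{ with }|x|<q^B\},
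\]
where $\psi$ is the standard additive character and $\alpha$ lies in the unit interval $\TT$ of $\F_q((t^{-1}))$.

\begin{theorem}\label{Th:Radical}
Let $\cha(K)=2$. For all integers $0\leq k\leq B$ we have
\[
\meas\{\alpha\in\TT\colon\#R_B(\alpha)\geq q^k\}\ll q^{-3k}\,2^{-\sqrt{\min\{k,B-k\}}/40}.
\]
\end{theorem}

The bound $O(q^{-3k})$ alone would give $N(P)\ll|P|^3\log|P|$. The second factor is summable over $k$, and this is what removes the logarithm.

\subsection*{Outline}
We use neither the delta method nor $L$-functions. A large radical contains pairs $(h_1,h_2)$ with a prescribed large common factor $e$. The measure of the set of $\alpha$ whose radical contains a given pair is expressed in Section~\ref{Se:Background} by counting points on a cubic surface. In Section~\ref{Se:Surface} we bound this count without any loss, even when $e$ has a very large prime factor.

A pair of multiples of $e$ stays in the radical when $\alpha$ is translated by a fraction with denominator $e$. Our key observation, Lemma~\ref{Le:Extra}, is that for a typical pair each prime $\varpi\mid e$ supplies one further translation with this property, of denominator $\varpi^3$. Thus $w$ prime factors give a group of $2^w|e|$ translations. In Section~\ref{Se:Large} we show that, outside a small exceptional set, each coset of this group contains at most one $\alpha$ with a large radical. This saves a factor $2^{w}$ and proves Theorem~\ref{Th:Radical}. The other theorems are deduced in Section~\ref{Se:Circle}. Restricting variables to multiples of $\varpi$ and then working modulo $\varpi^3$ is a familiar device, which underlies Vaughan's iterative method~\cite{Vaughan} and Wooley's efficient congruencing~\cite{Wooley}.

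\subsection*{Conventions}
From now on $q$ is a power of $2$. Primes are monic irreducible polynomials, and $\omega(e)$ is the number of primes dividing $e$. The derivative of $f\in\O$ with respect to $t$ is $f'$. Implied constants depend only on $q$ and on $\varepsilon>0$, whose value may vary between occurrences. We freely use that a non-zero $f\in\O$ has $O(|f|^\varepsilon)$ divisors.

\section{Function field background}\label{Se:Background}
Let $K_\infty=\F_q((t^{-1}))$ and $\TT=\{\alpha\in K_\infty\colon|\alpha|<1\}$, and normalise the Haar measure so that $\meas(\TT)=1$. We identify $\TT$ with $K_\infty/\O$. Multiplication by a non-zero polynomial then preserves the measure on $\TT$. For $\alpha=\sum_i\alpha_it^i$ we set
\[
\psi(\alpha)=(-1)^{\operatorname{Tr}_{\F_q/\F_2}(\alpha_{-1})}.
\]
The functions $\alpha\mapsto\psi(\alpha m)$ with $m\in\O$ are orthonormal on $\TT$. For non-zero $d\in\O$, the map $(\beta,x)\mapsto\psi(\beta x)$ is a perfect pairing between $d^{-1}\O/\O$ and $\O/d\O$.

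We write $\widehat{B}=q^B$ and $V_B=\{x\in\O\colon|x|<\widehat{B}\}$. For a finite additive subgroup $U\subset\O$ and non-zero $d\in\O$ we put
\[
U[d]=U\cap d\O,\qquad\text{so that}\qquad\#U[d]\geq\#U/|d|.
\]
If $\deg d\leq B$, then $V_B[d]=dV_{B-\deg d}$ and $V_B$ surjects onto $\O/d\O$.

\medskip
\noindent\textbf{The radical.}
For $h,x\in\O$ let
\[
\langle h,x\rangle_\alpha=\psi(\alpha(h^2x+hx^2)).
\]
This is symmetric in $h$ and $x$, and it is a character in each of $h$, $x$ and $\alpha$. The group $R_B(\alpha)$ is the kernel of this pairing on $V_B$. Since $\langle dh,dx\rangle_\alpha=\langle h,x\rangle_{\alpha d^3}$, we have
\begin{equation}\label{Eq:Descent}
R_B(\alpha)[d]\subset d\,R_{B-\deg d}(\alpha d^3)\qquad(\deg d\leq B).
\end{equation}
The Weyl sum $T(\alpha)=\sum_{x\in V_B}\psi(\alpha x^3)$ is real and satisfies
\begin{equation}\label{Eq:Gauss}
T(\alpha)^2=\sum_{h\in V_B}\psi(\alpha h^3)\sum_{x\in V_B}\langle h,x\rangle_\alpha\leq\widehat{B}\,\#R_B(\alpha).
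\end{equation}

\medskip
\noindent\textbf{Pairs.}
For $\bm{h}=(h_1,h_2)\in\O^2$ we define
\[
\Delta(\bm{h})=h_1h_2(h_1^3+h_2^3)\qquad\text{and}\qquad W(\bm{h})=(h_1h_2)'.
\]
Note that $\Delta(d\bm{h})=d^5\Delta(\bm{h})$ and $W(d\bm{h})=d^2W(\bm{h})$. We call $\bm{h}$ \emph{non-degenerate} if $\Delta(\bm{h})\neq0$. A subgroup of $\O$ of order $\sigma\geq8$ contains at least
\begin{equation}\label{Eq:ManyPairs}
(\sigma-1)(\sigma-4)\geq2\sigma
\end{equation}
non-degenerate pairs.

For $\bm{h}\in V_B^2$ let $n_B(\bm{h})$ be the number of $\bm{x}\in V_B^2$ with
\begin{equation}\label{Eq:Surface}
h_1x_1(h_1+x_1)=h_2x_2(h_2+x_2).
\end{equation}
These $\bm{x}$ form an additive group. The set
\[
\mathcal{Y}(\bm{h})=\{\alpha\in\TT\colon h_1,h_2\in R_B(\alpha)\}
\]
has indicator function $\widehat{B}^{-2}\sum_{\bm{x}\in V_B^2}\langle h_1,x_1\rangle_\alpha\langle h_2,x_2\rangle_\alpha$. Integrating over $\TT$ gives
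\begin{equation}\label{Eq:MeasY}
\meas\mathcal{Y}(\bm{h})=\widehat{B}^{-2}n_B(\bm{h}).
\end{equation}

\section{Local estimates}\label{Se:Local}
In this section we study how the radical changes when a fraction is added to $\alpha$. We say that $\beta\in K/\O$ \emph{kills} $h\in\O$ if $\langle h,x\rangle_\beta=1$ for all $x\in\O$. Throughout, $\varpi$ is a prime.

\begin{lemma}\label{Le:Simple}
If $\varpi\nmid h$, then at most two elements of $\varpi^{-1}\O/\O$ kill $h$. If $\beta\in\varpi^{-1}\O/\O$ is non-zero, then the polynomials killed by $\beta$ lie in at most four classes modulo $\varpi$.
\end{lemma}
\begin{proof}
Let $\operatorname{Tr}$ be the trace from $\O/\varpi\O$ to $\F_2$. There is an isomorphism $\beta\mapsto b$ from $\varpi^{-1}\O/\O$ to $\O/\varpi\O$ such that $\psi(\beta y)=(-1)^{\operatorname{Tr}(by)}$ for all $y\in\O$. We have
\[
\operatorname{Tr}(bh^2x+bhx^2)=\operatorname{Tr}((b^2h^4+bh)x^2).
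\]
Hence $\beta$ kills $h$ if and only if $bh(bh^3+1)\equiv0\bmod\varpi$, and both claims follow.
\end{proof}

\begin{lemma}\label{Le:Higher}
Let $\beta\in\varpi^{-3}\O/\O$ with $\varpi\beta\neq0$. Then the multiples of $\varpi$ killed by $\beta$ lie in at most $|\varpi|$ classes modulo $\varpi^3$.
\end{lemma}
\begin{proof}
Write $\beta=a/\varpi^3$ with $\varpi^2\nmid a$, so that
\[
\langle\varpi g,x\rangle_\beta=\psi\left(\frac{a(gx^2+\varpi g^2x)}{\varpi^2}\right).
\]
The $g$ for which this is always $1$ form a subgroup of $\O/\varpi^2\O$. If $\varpi\mid a$, then the expression equals $\psi((a/\varpi)gx^2/\varpi)$. Every residue modulo $\varpi$ is a square, so the subgroup is $\varpi\O/\varpi^2\O$. If $\varpi\nmid a$ and $g=\varpi g_0$, then the expression equals $\psi(ag_0x^2/\varpi)$. In this case the subgroup meets $\varpi\O/\varpi^2\O$ trivially. In both cases its order is at most $|\varpi|$.
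\end{proof}

The next lemma is the source of the extra saving in Theorem~\ref{Th:Radical}. For $\bm{g}\in\O^2$ let $Z_\varpi(\bm{g})$ be the group of $\bm{x}\in(\O/\varpi\O)^2$ such that
\begin{equation}\label{Eq:Z}
g_1x_1^2+g_2x_2^2+\varpi(g_1^2x_1+g_2^2x_2)\equiv0\bmod\varpi^2.
\end{equation}
In characteristic $2$ this congruence indeed depends only on $\bm{x}$ modulo $\varpi$.

\begin{lemma}\label{Le:Extra}
Suppose that $\varpi\nmid\Delta(\bm{g})$. Then $\#Z_\varpi(\bm{g})\leq2$, with equality if $\varpi\nmid W(\bm{g})$. Moreover, exactly $|\varpi|\,\#Z_\varpi(\bm{g})$ elements of $\varpi^{-3}\O/\O$ kill both $\varpi g_1$ and $\varpi g_2$.
\end{lemma}
\begin{proof}
As $\varpi\nmid\varpi'$, a polynomial $f$ is divisible by $\varpi^2$ if and only if $\varpi$ divides $f$ and $f'$. Thus~\eqref{Eq:Z} is equivalent to
\[
g_1x_1^2+g_2x_2^2\equiv0,\qquad g_1'x_1^2+g_2'x_2^2+\varpi'(g_1^2x_1+g_2^2x_2)\equiv0\pmod\varpi.
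\]
Write $g_1\equiv a^2$ and $g_2\equiv b^2\bmod\varpi$. The first congruence says that $\bm{x}=\lambda(b,a)$ with $\lambda\in\O/\varpi\O$. The second then becomes
\[
W(\bm{g})\lambda^2+\varpi'ab(a^3+b^3)\lambda\equiv0\bmod\varpi.
\]
The square of $ab(a^3+b^3)$ is congruent to $\Delta(\bm{g})$, so the coefficient of $\lambda$ is non-zero. This proves the first claim.

The map $\bm{x}\mapsto\sum_i\varpi g_ix_i(\varpi g_i+x_i)$ is a homomorphism from $(\O/\varpi\O)^2$ to $\O/\varpi^3\O$ with kernel $Z_\varpi(\bm{g})$. The elements that we wish to count form the annihilator of its image. The image has order $|\varpi|^2/\#Z_\varpi(\bm{g})$, and the second claim follows.
\end{proof}

Finally, we bound the average size of the radical over translates with a square-free denominator.

\begin{lemma}\label{Le:Average}
Let $e$ be square-free with $\deg e\leq B$, and let $d\neq0$ be coprime to $e$. Then $R_B(\alpha)[e]$ is unchanged when $\alpha$ is translated by $e^{-1}\O/\O$. If $\mathcal{E}\subset\TT$ is measurable and invariant under these translations, then for $\rho>0$ we have
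\[
\meas\{\alpha\in\mathcal{E}\colon\#R_B(\alpha)[d]\geq\rho\}\leq\frac{3^{\omega(e)}}{\rho}\int_{\mathcal{E}}\#R_B(\alpha)[de]\dd\alpha.
\]
\end{lemma}
\begin{proof}
The first claim holds because $e^{-1}\O/\O$ kills every multiple of $e$. For the second, it is enough to show that
\begin{equation}\label{Eq:Average}
\frac{1}{|\varpi|}\sum_{\beta\in\varpi^{-1}\O/\O}\#R_B(\alpha+\beta)[d]\leq3\,\#R_B(\alpha)[d\varpi]
\end{equation}
whenever $\varpi\nmid d$ and $\deg\varpi\leq B$. Indeed, we may then integrate over $\mathcal{E}$, treat the primes dividing $e$ one at a time and apply Markov's inequality.

Consider the pairing $\langle\cdot,\cdot\rangle_\alpha$ on $V_B\times V_B[\varpi]$. Its right kernel is $R_B(\alpha)[\varpi]$. Its left kernel $X$ therefore has order $|\varpi|\,\#R_B(\alpha)[\varpi]$, and it contains $R_B(\alpha)[\varpi]$. Intersecting with $d\O$, we get
\[
\#X[d]\leq|\varpi|\,\#R_B(\alpha)[d\varpi].
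\]
Each group $R_B(\alpha+\beta)[d]$ in~\eqref{Eq:Average} lies in $X[d]$. If $h$ belongs to the groups for $\beta_1$ and $\beta_2$, then $\beta_1-\beta_2$ kills $h$, because $V_B$ surjects onto $\O/\varpi\O$. By Lemma~\ref{Le:Simple}, each $h\in X[d]$ with $\varpi\nmid h$ is thus counted at most twice in the sum. The multiples of $\varpi$ contribute exactly $|\varpi|\,\#R_B(\alpha)[d\varpi]$ to it. This gives~\eqref{Eq:Average}.
\end{proof}

\section{Rational points on a cubic surface}\label{Se:Surface}
We now show that $n_B(\bm{h})$ is bounded on average over non-degenerate pairs, even when $h_1$ and $h_2$ share a large prime factor. We begin with an estimate that loses an $\varepsilon$.

\begin{lemma}\label{Le:Conic}
Let $\varpi$ be a prime or $1$, and suppose that $G=\widehat{B}/|\varpi|\geq1$. Let $\bm{g}$ denote a non-degenerate pair with $|\bm{g}|<G$. Then $n_B(\varpi\bm{g})\ll G^\varepsilon$ if $W(\bm{g})\neq0$, and
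\[
\sum_{\bm{g}\colon W(\bm{g})=0}n_B(\varpi\bm{g})\ll G^{3/2+\varepsilon}.
\]
\end{lemma}
\begin{proof}
Write $\bm{g}=f\bm{k}$ with $f$ monic and $k_1,k_2$ coprime, and put $E=\varpi f$. Then~\eqref{Eq:Surface} reads
\begin{equation}\label{Eq:Conic}
k_1x_1^2+k_2x_2^2=E(k_1^2x_1+k_2^2x_2).
\end{equation}

\noindent\textbf{Case 1:} $W(\bm{g})\neq0$. Here $k_1/k_2$ is not a square in $K$, so the additive map $(u,v)\mapsto k_1u^2+k_2v^2$ is injective. Write a non-zero solution as $\bm{x}=\lambda(u,v)$ with $\lambda$ monic and $u,v$ coprime. With $A=k_1u^2+k_2v^2\neq0$ and $\ell=k_1^2u+k_2^2v$, we have $\lambda A=E\ell$. The identities
\[
k_1^3A+\ell^2=k_2(k_1^3+k_2^3)v^2,\qquad k_2^3A+\ell^2=k_1(k_1^3+k_2^3)u^2
\]
now show that $A$ divides $E\Delta(\bm{k})=\varpi f\Delta(\bm{k})$. This polynomial has $O(G^\varepsilon)$ divisors. Since $A$ determines $(u,v)$ and then $\lambda$, the first claim follows.

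\noindent\textbf{Case 2:} $W(\bm{g})=0$. Now $k_1k_2$ is a square, whence $k_1=a^2$ and $k_2=b^2$ with $a,b$ coprime. Put $z=ax_1+bx_2$, so that $|z|<\widehat{B}G^{1/2}$ and
\[
z^2=E(a^4x_1+b^4x_2).
\]
The linear forms $ax_1+bx_2$ and $a^4x_1+b^4x_2$ have determinant $\Delta(\bm{k})^{1/2}\neq0$, so $z$ determines $\bm{x}$. Moreover, $z$ is divisible by the product $E_0$ of the primes dividing $E$.

By~\eqref{Eq:Conic} we have $a^2\mid x_2(x_2+Eb^2)$. Thus each prime power dividing $a$ divides $x_2$ or $x_2+Eb^2$. It follows that $x_2$, and hence $z$, lies in one of at most $2^{\omega(a)}$ classes modulo $a$. The same argument applies modulo $b$. Therefore $z$ lies in one of $O(G^\varepsilon)$ classes modulo $\operatorname{lcm}(ab,E_0)$, and
\[
n_B(\varpi\bm{g})\ll G^\varepsilon\left(1+\frac{\widehat{B}G^{1/2}}{|E_0|}\cdot\frac{|\gcd(a,E_0)|}{|a|}\cdot\frac{|\gcd(b,E_0)|}{|b|}\right).
\]
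There are $O(G^{1+\varepsilon})$ triples $(f,a,b)$, since $|fa^2|,|fb^2|<G$. For the second term we use
\[
\sum_{0<|a|<G}\frac{|\gcd(a,E_0)|}{|a|}\leq\sum_{c\mid E_0}\ \sum_{0<|a_0|<G}\frac{1}{|a_0|}\ll G^\varepsilon,
\]
together with Rankin's bound
\[
\sum_{|f|<G}\frac{|\varpi|}{|E_0|}\leq\frac{G^\varepsilon}{1-2^{-\varepsilon}}\prod_{\pi\text{ prime}}\left(1+\frac{1}{|\pi|(|\pi|^\varepsilon-1)}\right)\ll G^\varepsilon.
\]
As $\widehat{B}=G|\varpi|$, the total is $O(G^{3/2+\varepsilon})$.
\end{proof}

Next we separate the points on lines from the rest of the surface~\eqref{Eq:Surface}. The exponent $5/3$ below is the one found by Hooley~\cite{Hooley80} for equal sums of two integer cubes. The idea of choosing between the conic fibrations attached to three coplanar lines is taken from Heath-Brown~\cite{HB97}.

\begin{lemma}\label{Le:Paucity}
For any set $\mathcal{H}\subset V_B^2$ of non-degenerate pairs we have
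\[
\sum_{\bm{h}\in\mathcal{H}}n_B(\bm{h})\leq16\,\#\mathcal{H}+O(\widehat{B}^{5/3+\varepsilon}).
\]
\end{lemma}
\begin{proof}
A solution of~\eqref{Eq:Surface} amounts to two triples $\bm{s}_i=(h_i,x_i,h_i+x_i)\in V_B^3$, each with sum zero, that have the same product. Call the solution \emph{trivial} if this product vanishes, or if $\bm{s}_1$ and $\zeta\bm{s}_2$ have an entry in common for some $\zeta\in\F_q$ with $\zeta^3=1$.

Fix a non-degenerate $\bm{h}$. There are four solutions with vanishing product. For any other trivial solution, $\bm{s}_1$ and $\zeta\bm{s}_2$ have the same sum, the same non-zero product and a common entry. They are therefore permutations of one another. Since $h_1\neq\zeta h_2$, their entries are $h_1$, $\zeta h_2$ and $h_1+\zeta h_2$. This leaves four choices of $\bm{x}$ for each $\zeta$, so there are at most $16$ trivial solutions for the given $\bm{h}$.

It remains to count all non-trivial solutions $(\bm{h},\bm{x})\in V_B^4$. For these $\bm{h}$ is automatically non-degenerate. Their set is stable under exchanging the triples and under permuting the entries of either one. At the cost of a constant factor we may thus assume that $|h_1|$ is maximal among all six entries. As $h_1$ divides the product of the entries of $\bm{s}_2$, we may also assume that $E=\gcd(h_1,h_2)$ satisfies $|E|\geq|h_1|^{1/3}$. Then $\bm{h}=E\bm{k}$ with $|\bm{k}|<\widehat{B}^{2/3}$, and the number of such $\bm{h}$ is at most
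\[
\sum_{0<|\bm{k}|<\widehat{B}^{2/3}}\frac{\widehat{B}}{|\bm{k}|}\ll\widehat{B}^{5/3}.
\]
An application of Lemma~\ref{Le:Conic} with $\varpi=1$ completes the proof.
\end{proof}

For a prime $\varpi$ and $G\geq1$ we have
\begin{equation}\label{Eq:DeltaDiv}
\#\{\bm{g}\in\O^2\colon|\bm{g}|<G,\ \Delta(\bm{g})\neq0,\ \varpi\mid\Delta(\bm{g})\}\ll G^2/|\varpi|+G.
\end{equation}
Indeed, either $g_1$ is a non-zero multiple of $\varpi$, or $g_1$ confines $g_2$ to at most four classes modulo $\varpi$. We can now prove the estimate that will be used in the next section.

\begin{lemma}\label{Le:Pairs}
Let $\varpi$ be a prime with $G=\widehat{B}/|\varpi|\geq1$, and let $\mathcal{G}$ be a set of non-degenerate pairs $\bm{g}$ with $|\bm{g}|<G$. Then
\[
\sum_{\bm{g}\in\mathcal{G}}\meas\mathcal{Y}(\varpi\bm{g})\ll|\varpi|^{-2}\left(\frac{\#\mathcal{G}}{G^2}+G^{-1/12}\right).
\]
\end{lemma}
\begin{proof}
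By~\eqref{Eq:MeasY} we must show that $\sum_{\bm{g}\in\mathcal{G}}n_B(\varpi\bm{g})\ll\#\mathcal{G}+G^{23/12}$. If $|\varpi|\leq G^{1/10}$, then $\widehat{B}^{5/3}\leq G^{11/6}$ and Lemma~\ref{Le:Paucity} suffices.

Suppose that $|\varpi|>G^{1/10}$. By~\eqref{Eq:DeltaDiv} and Lemma~\ref{Le:Conic}, the pairs with $\varpi\mid\Delta(\bm{g})$ contribute $O(G^{19/10+\varepsilon})$. For any other pair, reduction modulo $\varpi$ maps the group counted by $n_B(\varpi\bm{g})$ to $Z_\varpi(\bm{g})$. Its kernel consists of the vectors $\varpi\bm{y}$ with $\bm{y}$ counted by $n_{B-\deg\varpi}(\bm{g})$. Hence Lemma~\ref{Le:Extra} gives
\[
n_B(\varpi\bm{g})\leq2\,n_{B-\deg\varpi}(\bm{g}).
\]
By Lemma~\ref{Le:Paucity} with $B-\deg\varpi$ in place of $B$, these pairs contribute $O(\#\mathcal{G}+G^{5/3+\varepsilon})$.
\end{proof}

\section{Large radicals}\label{Se:Large}
\subsection{A first estimate}
We start with a bound that has the right exponent, but no additional saving.

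\begin{lemma}\label{Le:Weak}
Let $d\in\O\setminus\{0\}$ and $\rho\geq8q|d|$. Then
\[
\meas\{\alpha\in\TT\colon\#R_B(\alpha)[d]\geq\rho\}\ll\rho^{-3}\left(|d|^{-2}+(\rho/\widehat{B})^{1/12}\right).
\]
Consequently, for all $B\geq0$ and $\rho>0$ we have
\begin{equation}\label{Eq:Weak}
\meas\{\alpha\in\TT\colon\#R_B(\alpha)\geq\rho\}\ll\rho^{-3}.
\end{equation}
\end{lemma}
\begin{proof}
The sets are empty unless $\rho\leq\widehat{B}$. Choose a prime $\varpi$ with $8|\varpi|\leq\rho<8q|\varpi|$. Then $|\varpi|>|d|$, so $\varpi\nmid d$. The first set lies in
\[
\mathcal{E}=\{\alpha\in\TT\colon\#R_B(\alpha)[d\varpi]\geq8\},
\]
which is invariant under $\varpi^{-1}\O/\O$. By Lemma~\ref{Le:Average} and~\eqref{Eq:ManyPairs}, its measure is at most
\[
\frac{3}{\rho}\int_{\mathcal{E}}\#R_B(\alpha)[d\varpi]\dd\alpha\leq\frac{3}{\rho}\sum_{\bm{g}\in\mathcal{G}}\meas\mathcal{Y}(\varpi\bm{g}).
\]
Here $\mathcal{G}$ consists of the non-degenerate $\bm{g}\equiv\bm{0}\bmod d$ with $|\bm{g}|<G=\widehat{B}/|\varpi|$. Since $\#\mathcal{G}\leq G^2/|d|^2$, Lemma~\ref{Le:Pairs} gives the first claim. Taking $d=1$ gives~\eqref{Eq:Weak}, which is trivial for $\rho<8q$.
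\end{proof}

\subsection{Choice of the modulus}
The rest of this section is devoted to the proof of Theorem~\ref{Th:Radical}. We abbreviate $R_B(\alpha)$ to $R(\alpha)$ and put
\[
\rho=q^k,\qquad\kappa=\min\{k,B-k\},\qquad\mathcal{A}=\{\alpha\in\TT\colon\#R(\alpha)\geq\rho\}.
\]
In view of~\eqref{Eq:Weak} we may assume that $\kappa$ is sufficiently large. Let
\[
D=\lfloor\sqrt{\kappa}/2\rfloor,\qquad w=\lfloor D/20\rfloor,\qquad L=\widehat{D}^{1/5}.
\]
Our task is to show that
\begin{equation}\label{Eq:Goal}
\meas\mathcal{A}\ll2^{-w}\rho^{-3}.
\end{equation}
There are $\gg\widehat{D}/D$ primes of degree $D$, so we can choose a product $d$ of $w$ distinct such primes. Note that $\deg d\leq\kappa/80$. We then choose a prime $\varpi$ such that
\[
e=d\varpi\qquad\text{has degree}\qquad k-3.
\]
Thus $\deg\varpi\geq\kappa/2>D$, the polynomial $e$ is square-free and $\rho=q^3|e|\geq8|e|$. In particular,
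\begin{equation}\label{Eq:Eight}
\#R(\alpha)[e]\geq8\qquad\text{for }\alpha\in\mathcal{A}.
\end{equation}

Any $\beta\in e^{-3}\O/\O$ has a partial fraction decomposition $\beta=\sum_{\pi\mid e}\beta_\pi$ with $\beta_\pi\in\pi^{-3}\O/\O$, where $\pi$ runs over primes. Suppose that $h\in\O$ is such that, for each $\pi\mid e$, either $\pi\mid h$ or $\pi\beta_\pi=0$. Then $\langle h,x\rangle_{\beta_\pi}$ depends only on $x$ modulo $\pi$. As $V_B$ surjects onto $\O/e\O$, the Chinese remainder theorem shows that for such $h$ and $\beta$ we have
\begin{equation}\label{Eq:CRT}
\langle h,x\rangle_\beta=1\text{ for all }x\in V_B\quad\Longleftrightarrow\quad\beta_\pi\text{ kills }h\text{ for every }\pi\mid e.
\end{equation}

We call a non-degenerate pair $\bm{h}=e\bm{g}\in V_B[e]^2$ \emph{good} if $\Delta(\bm{g})$ is coprime to $e$ and $W(\bm{g})$ is coprime to $d$, and \emph{bad} otherwise. Here $|\bm{g}|<H$, where $H=\widehat{B}/|e|\geq q^\kappa$.

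Let $\pi\mid d$. The map $g\mapsto(g,g')$ is a bijection from $\O/\pi^2\O$ to $(\O/\pi\O)^2$, and $W(\bm{g})=g_1'g_2+g_1g_2'$. Since $|\pi|^2\leq H$, only $O(H^2/\widehat{D})$ pairs $\bm{g}$ satisfy $\pi\mid W(\bm{g})$. Together with~\eqref{Eq:DeltaDiv}, this shows that there are $O(wH^2/\widehat{D})$ bad pairs. We apply Lemma~\ref{Le:Pairs} to the pairs $d\bm{g}$, with $G=|d|H$. Using $|d|^2G^{-1/12}\leq q^{\kappa/40-\kappa/12}\leq\widehat{D}^{-1}$, we obtain
\begin{equation}\label{Eq:GoodBad}
\sum_{\bm{h}\text{ good}}\meas\mathcal{Y}(\bm{h})\ll|e|^{-2}\qquad\text{and}\qquad\sum_{\bm{h}\text{ bad}}\meas\mathcal{Y}(\bm{h})\ll w\widehat{D}^{-1}|e|^{-2}.
\end{equation}

\subsection{The exceptional sets}
Write $R^*(\alpha)=R_{B-\deg e}(\alpha e^3)$ and $S=|\varpi|/(L\widehat{D})$. We remove from $\mathcal{A}$ the following three subsets of $\TT$.
\begin{itemize}
\item $\mathcal{E}_1$ is the set of $\alpha$ such that $R(\alpha)[e]$ contains at least $\#R(\alpha)[e]$ bad pairs.
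\item $\mathcal{E}_2$ is the set of $\alpha$ such that $R(\alpha)[e]$ contains at least $\#R(\alpha)[e]$ good pairs and $\#R^*(\alpha)>L$.
\item $\mathcal{E}_3$ is the set of $\alpha$ such that $\#R(\alpha)[d]\leq L|\varpi|$ and $\#R(\alpha)[d\pi^2]\geq S$ for some prime $\pi\mid d$.
\end{itemize}
The first two sets are invariant under $e^{-1}\O/\O$ and the third is invariant under $d^{-1}\O/\O$.

\begin{lemma}\label{Le:Exceptional}
For $i=1,2,3$ we have $\meas(\mathcal{A}\cap\mathcal{E}_i)\ll2^{-w}\rho^{-3}$.
\end{lemma}
\begin{proof}
Since $L\geq16^w$, it suffices to obtain the bound $O(w6^wL^{-1}\rho^{-3})$ in each case. Lemma~\ref{Le:Average} and~\eqref{Eq:GoodBad} give
\[
\meas(\mathcal{A}\cap\mathcal{E}_1)\leq\frac{3^{w+1}}{\rho}\sum_{\bm{h}\text{ bad}}\meas\mathcal{Y}(\bm{h})\ll w3^w\widehat{D}^{-1}\rho^{-3}.
\]

In the same way,
\[
\meas(\mathcal{A}\cap\mathcal{E}_2)\leq\frac{3^{w+1}}{\rho}\sum_{\bm{h}\text{ good}}\meas\{\alpha\in\mathcal{Y}(\bm{h})\colon\#R^*(\alpha)>L\}.
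\]
Fix a good pair $\bm{h}=e\bm{g}$ and a coset of $e^{-3}\O/\O$ in $\TT$. The group $R^*(\alpha)$ is constant on this coset. By~\eqref{Eq:Descent}, the coset can meet $\mathcal{Y}(\bm{h})$ only if $g_1,g_2\in R^*(\alpha)$. By~\eqref{Eq:CRT} and Lemma~\ref{Le:Extra}, applied to $(e/\pi)\bm{g}$ for each $\pi\mid e$, at most $2^{w+1}|e|$ of its $|e|^3$ elements lie in $\mathcal{Y}(\bm{h})$. The sum over $\bm{h}$ is therefore at most
\[
\frac{2^{w+1}}{|e|^2}\int_{\#R^*(\alpha)>L}(\#R^*(\alpha))^2\dd\alpha.
\]
The map $\alpha\mapsto\alpha e^3$ preserves the measure, so the integral is $O(L^{-1})$ by~\eqref{Eq:Weak} and a dyadic decomposition. Hence $\meas(\mathcal{A}\cap\mathcal{E}_2)\ll6^wL^{-1}\rho^{-3}$.

For the last set, note that $\deg(d\pi^2)\leq\kappa/80+\sqrt{\kappa}$ for $\pi\mid d$. As $\kappa$ is large, we have $S\geq8q|d\pi^2|$ and $(S/\widehat{B})^{1/12}\leq q^{-\kappa/12}\leq|d\pi^2|^{-2}$. Lemma~\ref{Le:Weak} therefore yields
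\[
\meas\mathcal{E}_3\ll wS^{-3}|d|^{-2}\widehat{D}^{-4}=\frac{wL^3}{\widehat{D}|\varpi||e|^2}.
\]
We now apply Lemma~\ref{Le:Average} with the square-free modulus $d$, and find that
\[
\meas(\mathcal{A}\cap\mathcal{E}_3)\leq\frac{3^w}{\rho}\,L|\varpi|\meas\mathcal{E}_3\ll w3^wL^4\widehat{D}^{-1}\rho^{-3}=w3^wL^{-1}\rho^{-3}.\qedhere
\]
\end{proof}

\subsection{Separation}
Let $\mathcal{A}^*=\mathcal{A}\setminus(\mathcal{E}_1\cup\mathcal{E}_2\cup\mathcal{E}_3)$ and suppose that $\alpha\in\mathcal{A}^*$. By~\eqref{Eq:ManyPairs}, \eqref{Eq:Eight} and the definition of $\mathcal{E}_1$, the group $R(\alpha)[e]$ contains at least $\#R(\alpha)[e]$ good pairs. As $\alpha\notin\mathcal{E}_2$, it follows that
\begin{equation}\label{Eq:Regular}
\alpha\in\bigcup_{\bm{h}\text{ good}}\mathcal{Y}(\bm{h})\qquad\text{and}\qquad\#R^*(\alpha)\leq L.
\end{equation}

\begin{lemma}\label{Le:Separation}
Let $\beta\in(d^3\varpi)^{-1}\O/\O$. If $\alpha$ and $\alpha+\beta$ both lie in $\mathcal{A}^*$, then $\beta=0$.
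\end{lemma}
\begin{proof}
Let
\[
X=\{h\in V_B\colon\langle h,x\rangle_\alpha=1\text{ for all }x\in V_B[e]\}.
\]
Then $R(\alpha)\subset X$ and $X[e]=eR^*(\alpha)$. Thus~\eqref{Eq:Regular} gives
\begin{equation}\label{Eq:X}
\#X[e]\leq L,\qquad\#X[d]\leq L|\varpi|,\qquad\#X\leq L|e|.
\end{equation}
In particular $\#R(\alpha)[d]\leq L|\varpi|$. Since $\alpha\notin\mathcal{E}_3$, we deduce that
\begin{equation}\label{Eq:NoExcess}
\#R(\alpha)[d\pi^2]<S\qquad\text{for all primes }\pi\mid d.
\end{equation}

We first show that $e\beta=0$. If $d\mid h$ and $e\mid x$, then $d^3\varpi\mid hx(h+x)$ and so $\langle h,x\rangle_\beta=1$. Hence $R(\alpha)[d]$ and $R(\alpha+\beta)[d]$ are both subgroups of $X[d]$. Each has order at least $\rho/|d|\geq|\varpi|$, so by~\eqref{Eq:X} their intersection $U$ has order at least $|\varpi|/L$. By~\eqref{Eq:CRT}, every $\beta_\pi$ kills every element of $U$. Suppose that $\pi\beta_\pi\neq0$ for some $\pi\mid d$. Then Lemma~\ref{Le:Higher} gives
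\[
\#R(\alpha)[d\pi^2]\geq\#U[\pi^3]\geq\#U/\widehat{D}\geq S,
\]
contrary to~\eqref{Eq:NoExcess}. Thus $e\beta=0$.

It follows that all of $R(\alpha+\beta)$ lies in $X$. By~\eqref{Eq:X}, the group $U_1=R(\alpha)\cap R(\alpha+\beta)$ has order at least $\rho^2/(L|e|)\geq4|e|/L$. Again by~\eqref{Eq:CRT}, every $\beta_\pi$ kills every element of $U_1$. Suppose that $\beta_\pi\neq0$ for some $\pi\mid e$. By Lemma~\ref{Le:Simple}, the image of $U_1$ in $\O/e\O$ then has order at most $4|e|/|\pi|$. Therefore
\[
\#X[e]\geq\#U_1[e]\geq|\pi|/L\geq L^4,
\]
which contradicts~\eqref{Eq:X}. Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Radical}]
For a good pair $\bm{h}$, let $\Gamma(\bm{h})$ be the group of $\beta\in(d^3\varpi)^{-1}\O/\O$ that kill $h_1$ and $h_2$. Every element of $\varpi^{-1}\O/\O$ kills both polynomials. By Lemma~\ref{Le:Extra}, so do exactly $2|\pi|$ elements of $\pi^{-3}\O/\O$ for each $\pi\mid d$. Thus~\eqref{Eq:CRT} gives
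\[
\#\Gamma(\bm{h})=2^w|e|.
\]
The translates of $\mathcal{A}^*\cap\mathcal{Y}(\bm{h})$ by $\Gamma(\bm{h})$ all lie in $\mathcal{Y}(\bm{h})$, and they are pairwise disjoint by Lemma~\ref{Le:Separation}. From~\eqref{Eq:Regular} and~\eqref{Eq:GoodBad} we conclude that
\[
\meas\mathcal{A}^*\leq\frac{1}{2^w|e|}\sum_{\bm{h}\text{ good}}\meas\mathcal{Y}(\bm{h})\ll2^{-w}|e|^{-3}\ll2^{-w}\rho^{-3}.
\]
Together with Lemma~\ref{Le:Exceptional} this proves~\eqref{Eq:Goal}. The theorem follows, since $w=\sqrt{\kappa}/40+O(1)$.
\end{proof}

\section{Circle method}\label{Se:Circle}
Throughout this section $B=\deg P$. Splitting $\TT$ into the sets on which $q^k\leq\#R_B(\alpha)<q^{k+1}$ and applying Theorem~\ref{Th:Radical}, we obtain
\begin{equation}\label{Eq:Third}
\int_\TT(\#R_B(\alpha))^3\dd\alpha\ll\sum_{\kappa\geq0}2^{-\sqrt{\kappa}/40}\ll1.
\end{equation}
For a parameter $L\geq q$ the same argument gives
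\begin{equation}\label{Eq:Middle}
\int_{L<\#R_B(\alpha)<\widehat{B}/L}(\#R_B(\alpha))^3\dd\alpha\ll\sum_{\kappa\geq\log_qL-1}2^{-\sqrt{\kappa}/40},
\end{equation}
which tends to zero as $L\to\infty$, uniformly in $B$.

\subsection{Upper bounds and sums of three cubes}
\begin{proof}[Proof of Theorem~\ref{Th:Main}]
Let $f(\alpha)=\prod_{i=1}^6T(F_i\alpha)$, so that $N(P)=\int_\TT f(\alpha)\dd\alpha$. Each map $\alpha\mapsto F_i\alpha$ preserves the measure. H\"older's inequality, \eqref{Eq:Gauss} and~\eqref{Eq:Third} therefore give
\begin{equation}\label{Eq:Sixth}
\int_\TT|f(\alpha)|\dd\alpha\leq\int_\TT T(\alpha)^6\dd\alpha\ll|P|^3.
\end{equation}
The lower bound $M(P)\geq|P|^3$ comes from the solutions with $x_i=x_{i+3}$ for $i=1,2,3$.
\end{proof}

For $n=4$, H\"older's inequality likewise gives $N(P)\leq(\int_\TT T(\alpha)^6\dd\alpha)^{2/3}\ll|P|^2$.

\begin{proof}[Proof of Theorem~\ref{Th:ThreeCubes}]
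Let $j\geq0$, and let $r(m)$ count the representations $m=x^3+y^3+z^3$ with $x,y,z$ monic of degree $j$. Any such $m$ is monic of degree $3j$. We have $\sum_mr(m)=q^{3j}$ and $\sum_mr(m)^2\leq M(t^{j+1})\ll q^{3j}$. By the Cauchy--Schwarz inequality, $r(m)>0$ for $\gg q^{3j}$ polynomials $m$. Taking $j=\lfloor J/3\rfloor$, we obtain $\gg q^J$ polynomials of the required shape with degree at most $J$.
\end{proof}

\subsection{The asymptotic formula}
We first check that a radical of bounded index can only occur on the major arcs.

\begin{lemma}\label{Le:Inverse}
For every $L\geq1$ there is an integer $j=j(q,L)\geq1$ with the following property. If $B\geq j$ and $\#R_B(\alpha)\geq\widehat{B}/L$, then there are $a,r\in\O$ with $0<|r|\leq q^{3j}$ and $|r\alpha-a|<q^{3j}\widehat{B}^{-3}$.
\end{lemma}
\begin{proof}
The group $R_{B-j}(\gamma)$ is constant on the cosets of $\{\gamma\colon|\gamma|<q^{-3(B-j)}\}$ in $\TT$. By~\eqref{Eq:Weak}, its order is at least $q^{B-j}/L$ on at most $C_0L^3$ of these cosets, where $C_0$ depends only on $q$. By~\eqref{Eq:Descent}, one of these cosets contains $\alpha d^3$ whenever $d$ is monic of degree $j$. If $q^j>C_0L^3$, then two distinct such polynomials $d_1,d_2$ give the same coset. We take $r=d_1^3-d_2^3$, which is non-zero because $d_1$ and $d_2$ are monic.
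\end{proof}

For $a,r\in\O$ with $r\neq0$ and for $\gamma\in K_\infty$, put
\[
S_r(a)=|r|^{-6}\sum_{|\bm{x}|<|r|}\psi\left(\frac{aF(\bm{x})}{r}\right),\qquad I(\gamma)=\int_{\TT^6}\psi(\gamma F(\bm{x}))\dd\bm{x}.
\]
The singular series and the singular integral are
\begin{equation}\label{Eq:Sing}
\mathfrak{S}(m)=\sum_{r\text{ monic}}\ \sum_{\substack{|a|<|r|\\(a,r)=1}}S_r(a)\,\psi\left(\frac{am}{r}\right),\qquad\mathfrak{I}(y)=\int_{K_\infty}I(\gamma)\psi(\gamma y)\dd\gamma.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Th:Asymp}]
We have $N(P;m)=\int_\TT f(\alpha)\psi(\alpha m)\dd\alpha$. For an integer $Y\geq0$, define the major arcs by
\[
\mathfrak{M}=\{a/r+\gamma P^{-3}\colon r\text{ monic},\ |a|<|r|\leq\widehat{Y},\ (a,r)=1,\ |\gamma|\leq\widehat{Y}\}.
\]
Suppose that $B$ is large in terms of $Y$ and $F$, so that the arcs are disjoint. For $|\gamma|\leq\widehat{Y}$, the function $\psi(\gamma F(\bm{y}))$ is constant on balls in $\TT^6$ whose radius depends only on $Y$ and $F$. As $\bm{x}\in V_B^6$ runs through a class modulo $r$, the points $\bm{x}/P$ are distributed equally among these balls. Hence
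\begin{equation}\label{Eq:Major}
f(a/r+\gamma P^{-3})=|P|^6S_r(a)I(\gamma)\qquad\text{on }\mathfrak{M}.
\end{equation}
Inserting this into~\eqref{Eq:Sixth} shows that
\[
\Bigg(\sum_{\substack{r\text{ monic}\\|r|\leq\widehat{Y}}}\ \sum_{\substack{|a|<|r|\\(a,r)=1}}|S_r(a)|\Bigg)\int_{|\gamma|\leq\widehat{Y}}|I(\gamma)|\dd\gamma\ll1
\]
uniformly in $Y$. Both factors are positive and non-decreasing in $Y$. The series and the integral in~\eqref{Eq:Sing} thus converge absolutely, and uniformly in $m$ and $y$.

Let $\rho(\alpha)=\max_i\#R_B(F_i\alpha)$, so that $|f(\alpha)|\leq|P|^3\rho(\alpha)^3$ by~\eqref{Eq:Gauss}. We apply~\eqref{Eq:Middle} to $F_i\alpha$ on the set where the maximum is attained at $i$. This allows us to choose $L=L(q,\eta)$ such that
\begin{equation}\label{Eq:Piece1}
\int_{L<\rho(\alpha)<|P|/L}|f(\alpha)|\dd\alpha\leq\frac{\eta}{3}|P|^3.
\end{equation}
Next we fix $Y$ large in terms of $q$, $F$, $L$ and $\eta$, and suppose that $B$ is large. By Lemma~\ref{Le:Inverse}, the set $\mathfrak{M}$ contains every $\alpha$ with $\rho(\alpha)\geq|P|/L$. By~\eqref{Eq:Major} and the convergence just established, we also have
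\begin{equation}\label{Eq:Piece2}
\left|\int_{\mathfrak{M}}f(\alpha)\psi(\alpha m)\dd\alpha-\mathfrak{S}(m)\,\mathfrak{I}(m/P^3)\,|P|^3\right|\leq\frac{\eta}{3}|P|^3
\end{equation}
for all $m\in\O$.

It remains to treat $\mathfrak{m}=\{\alpha\in\TT\setminus\mathfrak{M}\colon\rho(\alpha)\leq L\}$. Bessel's inequality gives
\[
\sum_{m\in\O}\left|\int_{\mathfrak{m}}f(\alpha)\psi(\alpha m)\dd\alpha\right|^2\leq\int_{\mathfrak{m}}|f(\alpha)|^2\dd\alpha\leq L^6|P|^6.
\]
The integral over $\mathfrak{m}$ therefore exceeds $\eta|P|^3/3$ in absolute value for at most $9L^6/\eta^2$ polynomials $m$. In combination with~\eqref{Eq:Piece1} and~\eqref{Eq:Piece2}, this proves the theorem for large $B$.

For the remaining values of $B$, note that $N(P;m)$ and $\mathfrak{I}(m/P^3)$ both vanish once $|m|\geq|P|^3\max_i|F_i|$. Only boundedly many $m$ are left, and we enlarge $C$ accordingly.
\end{proof}

\end{document}
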